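# Mapping tori of relatively hyperbolic groups via invariant currents

Claude

*Autonomous unpublished manuscript*

## 1. Results

Throughout, $G$ is a finitely generated group, hyperbolic relative to a finite, possibly empty, family $\mathcal P$ of infinite subgroups. Torsion is allowed. Let $\Pi$ be the set of conjugates of members of $\mathcal P$. A subgroup is *parabolic* if it lies in a member of $\Pi$. An element is *loxodromic* if it has infinite order and is not parabolic.

Let $\phi:G\to G$ be an injective endomorphism that is *type-preserving*: an infinite subgroup is parabolic if and only if its image is. Then $\phi$ induces an injection $\Pi\to\Pi$. Its mapping torus is
$$M=\langle G,t\mid tgt^{-1}=\phi(g),\ g\in G\rangle .$$
A *return map* is an endomorphism $\psi=\mathrm{ad}_g\circ\phi^n$ with $g\in G$ and $n\ge1$. It is conjugation by the element $s=gt^n$, of *height* $n$.

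- $\phi$ has *twins* if some return map sends each of two distinct members of $\Pi$ into itself.
- $\phi$ has a *periodic axis* if $\psi(h^i)=h^j$ for some return map $\psi$, loxodromic $h$ and $i,j\ne0$. An automorphism has no periodic axis exactly when it is atoroidal relative to $\mathcal P$.
- If $P\in\Pi$ and $sPs^{-1}\le P$, with $s=gt^n$ of least positive height, then $\langle P,s\rangle$ is the *suspension* of $P$. We take one suspension for each cycle of the induced map on $G\backslash\Pi$.

**Theorem A.** *Assume one of the following.*

*(a) $\phi$ is an automorphism, and $(G,\mathcal P)$ is arbitrary.*

*(b) $G$ is hyperbolic and $\mathcal P=\emptyset$.*

*(c) $G$ is a finite graph of groups with finite edge groups, and $\mathcal P$ consists of its infinite vertex groups.*

*Then $M$ is hyperbolic relative to the suspensions if and only if $\phi$ has no twins and no periodic axis.*

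**Corollary B.** *An ascending HNN extension of any hyperbolic group is hyperbolic if and only if it contains no Baumslag–Solitar group $BS(1,d)$, $d\ge1$.*

Let $X$ be the coned-off Cayley graph of $(G,\mathcal P)$. Write $|g|=d_X(1,g)$, and let $\tau$ be stable translation length in $X$. Call a subgroup $H$ *polynomial* if, for every finite $S\subset H$, the displacement $\min_x\max_{h\in S}d_X(x,\phi^n(h)x)$ is bounded by a polynomial in $n\geq0$.

**Theorem C.** *Let $\phi$ be any type-preserving automorphism of $(G,\mathcal P)$. There is a finite family $\mathcal Q$ of infinite, finitely generated, polynomial subgroups such that:*

1. *every infinite polynomial subgroup is conjugate into a member of $\mathcal Q$;*
2. *$G$ is hyperbolic relative to $\mathcal Q$, and $M$ is hyperbolic relative to the suspensions of $\mathcal Q$;*
3. *if $g$ has infinite order and is not conjugate into a member of $\mathcal Q$, then $\tau(\phi^n g)$ grows exponentially.*

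### Previous work and what is new

Brinkmann [Br] proved that atoroidal automorphisms of free groups have hyperbolic mapping tori. Dahmani and Li [DL] proved the "if" direction of Theorem A for automorphisms of free products. Theorem C with $\mathcal P=\emptyset$ is due to Gautero–Lustig, Ghosh [Gh] and Dahmani–Li for free groups, and to Dahmani and Krishna [DK] for torsion-free hyperbolic groups. Dahmani and Li also treat fully irreducible automorphisms of free products. See [DKM] for more on hyperbolic mapping tori of automorphisms.

For non-surjective maps, Corollary B is due to Mutanguha [Mu] when $G$ is free, after work of Kapovich [Ka]. Mutanguha proposed extending his theorem to torsion-free hyperbolic groups. Swathi Krishna's preprint [Kr] treats endomorphisms of free products that are strictly type-preserving relative to their maximal polynomially growing subgroups, with peripheral structure built from those subgroups.

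Theorems A(a) and C extend the results of [DL] and [DK] to **all finitely generated relatively hyperbolic groups**, with no hypothesis on torsion or on the peripheral subgroups. Corollary B extends Mutanguha's theorem on ascending HNN extensions to **all hyperbolic groups**. Theorem A(c) gives an exact criterion for endomorphisms of free products, which may distort the factors arbitrarily. For non-surjective maps outside cases (b) and (c), we prove the criterion only under the admissibility hypothesis of §2.

### Method

We show that exponential flaring holds unless $\phi$ fixes a geodesic current. A mass transport argument then extracts twins or a periodic axis from a fixed current.

Several ideas are borrowed. Currents have been used to prove flaring for free groups, for example in [Uy]. Section 4 adapts [BH], and counting illegal turns comes from [BFH]. The Hanna Neumann type count in §6 follows [Ka, Mu]. The construction in §7 is modelled on [MR]. The JSJ tree in §8 is analogous to the one relative to periodic subgroups in [AGH].

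## 2. Background

### Relative hyperbolicity

A *model* for $(G,\mathcal P)$ is a connected fine hyperbolic $G$-graph with finite quotient and finite edge stabilizers, whose infinite vertex stabilizers are the members of $\Pi$. Relative hyperbolicity means that a model exists [Bo]. Our default model is $X$, with vertex set $G\sqcup\Pi$.

Let $\partial^2G$ be the space of ordered pairs of distinct points of the Bowditch boundary. We use the following standard facts [Bo, O1, O2, Hr, GP].

**(H1)** The action on $X$ is acylindrical. A subgroup is either *elementary* (finite, parabolic or two-ended) or contains two independent loxodromics. The *axis* of a loxodromic $g$ is its pair of fixed points $\{g^-,g^+\}$. The stabilizer $E(g)$ of the axis is two-ended.

**(H2)** Fix a model. For $z\in\partial^2G$, let $\Gamma(z)$ be the set of edges lying on geodesics joining the two points of $z$. The number of edges of $\Gamma(z)$ in a ball is bounded in terms of the radius. The sets $\{z:e\in\Gamma(z)\}$ are compact, and every compact set is covered by finitely many of them. In particular, $G$ acts cocompactly on $\partial^2G$.

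**(H3)** Relative quasiconvexity is transitive. A type-preserving embedding $\iota:H\to G$ with relatively quasiconvex image induces a quasi-isometric embedding of models and an embedding of boundaries. The latter preserves parabolic points and non-parabolic points. A compact subset of $\partial^2G$ meets $g\iota(\partial^2H)$ for only finitely many cosets $g\iota(H)$.

**(H4)** If $H$ is relatively quasiconvex, there is $\sigma$ with the following property. For every $K$ there is $K'$ such that, if $x,y$ are within $X$-distance $K$ of $H$, then every group vertex of $[x,y]$ at distance at least $K'$ from both ends is within *word* distance $\sigma$ of $H$.

We also use the usual closing lemma: for a non-elementary action on a hyperbolic space with base point $o$, there are a finite set $S$ and a constant $c$ with $\max_{s\in S}\tau(gs)\ge d(o,go)-c$ for all $g$.

### Splittings over finite groups

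Simplicial actions on trees are taken to be cocompact and without inversions. Write $\mathrm{ell}(T)$ for the family of elliptic subgroups of $T$.

Fix a Stallings–Dunwoody tree $T_0$ for $G$ relative to $\mathcal P$ [GL1, §2.5]. Its edge stabilizers are finite. Its infinite vertex stabilizers, the *factors* of $G$, do not split over finite groups relative to the peripheral subgroups they contain. Factors are self-normalizing, and distinct factors have finite intersection. Letting a factor act on $T_0$ through $\phi$ shows that $\phi$ maps each factor into a factor.

**Definition.** The map $\phi$ is *admissible* if $\phi(G)$ is relatively quasiconvex and every return map sending a non-parabolic factor into itself sends it onto itself.

**(H5)** Let $T$ be a tree with finite edge stabilizers in which $\mathcal P$ is elliptic. Its vertex groups are relatively quasiconvex. There is an equivariant Borel map $\pi:\partial G\to V(T)\cup\partial T$ with $\pi^{-1}(v)=\partial G_v$ and with one point over each end. The two sides of an edge have closed preimages. If $g_i\to\xi$ and $\pi(\xi)$ is an end, then $g_ix\to\pi(\xi)$ for $x\in T$. This is the usual description of the boundary of such a splitting [Bo, Da].

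Let $b(T)$ be the number of orbits of oriented edges starting at branch vertices of $T$.

**Lemma 2.1.**

*(i) Fix a finitely generated group and $k$. For its minimal trees with edge stabilizers of order at most $k$, the number $b(T)$ is bounded, and chains of families $\mathrm{ell}(T)$ have bounded length.*

*(ii) There is no infinite sequence $G=G_0>G_1>\cdots$ in which each $G_{i+1}$ is an infinite vertex group of a nontrivial splitting of $G_i$ over finite groups relative to its peripheral subgroups.*

*Proof.* Put $\beta(T)=\sum_e|G_e|^{-1}-\sum_v|G_v|^{-1}$, summing over orbits, with $1/\infty=0$. Elementary collapses preserve $\beta$, so it depends only on $\mathrm{ell}(T)$ by [Fo].

Suppose $T$ is minimal and nontrivial, and give half of each edge term to each endpoint. A vertex of valence two then contributes zero to $\beta$. A branch vertex contributes at least a third of what it receives. Hence $b(T)\le6k\beta(T)$.

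(i) Linnell's theorem [Li] bounds the number of edge orbits of reduced trees with edge stabilizers of order at most $k$. This bounds $\beta$, and so $b$. By successive refinement, a strict chain of elliptic families is realized by a sequence of collapses of minimal trees. Each collapse lowers the number of orbits of maximal unbranched segments, which is bounded.

(ii) We may assume that every splitting has one edge. Inductively, each factor lies in $G_i$ or meets it in a finite group. Let $\beta_i$ be the value of $\beta$ on the minimal $G_i$-subtree of $T_0$.

Refine the splitting of $G_i$, with edge group $C$, by the minimal subtrees of its vertex groups in $T_0$. This shows that $\beta_i-\beta_{i+1}$ is $|C|^{-1}$ for an HNN extension, and $|C|^{-1}+\beta_W$ for an amalgam $G_{i+1}*_CW$. Here $\beta_W\ge0$ if $W$ is infinite, and $\beta_W=-|W|^{-1}>-|C|^{-1}$ otherwise. So $\beta_i$ strictly decreases.

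After erasing redundant vertices, these subtrees have boundedly many edge orbits, since $b\le 6k\beta_0$. Thus each $\beta_i$ is an element of a fixed finite set minus a sum of boundedly many unit fractions. Such numbers admit no infinite strictly decreasing sequence. ∎

### JSJ trees

**(J1)** [GL2, §9, especially Theorem 9.18]. Suppose $G$ is non-elementary and one-ended relative to a family $\mathcal H\supset\mathcal P$, which may be infinite. Let $\mathcal A$ be the class of elementary subgroups or of virtually cyclic subgroups. There is a JSJ tree over $\mathcal A$ relative to $\mathcal H$, invariant under automorphisms preserving $\mathcal P$ and $\mathcal H$. Each vertex group is either *rigid*, meaning elliptic in every splitting over $\mathcal A$ relative to $\mathcal H$, or QH with finite fibre.

We reserve "QH" for non-rigid vertices. A QH group maps with finite kernel onto the fundamental group of a compact hyperbolic 2-orbifold. Its *boundary subgroups* are the full preimages of those of the orbifold. Incident edge groups and infinite intersections with conjugates of members of $\mathcal H$ lie in boundary subgroups, and every boundary subgroup contains one of these.

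**(J2)** [GL1, §§3.3, 4.1]. For $\mathcal H=\mathcal P$ and $\mathcal A$ elementary, the tree is bipartite between maximal elementary vertex groups and non-elementary, relatively quasiconvex ones. The automorphisms of $(G,\mathcal P)$ preserving a non-elementary rigid vertex group induce a finite group of outer automorphisms of it.

Consequently, if an automorphism has no periodic axis, every vertex of the tree in (J2) is parabolic or QH. The infinite parabolic subgroups of a QH group are then exactly the infinite subgroups of its boundary subgroups.

## 3. Currents

In §§3–6, $\phi$ is admissible. We also write $\phi$ for its boundary map.

A *current* is a $G$-invariant positive Radon measure on $\partial^2G$. For $\iota$ as in (H3), define
$$\iota_*\mu=\sum_{g\in G/\iota(H)}g\cdot\iota(\mu).$$
By (H3) the sum is locally finite. The operation is continuous in the vague topology, functorial, and unchanged by composing $\iota$ with a conjugation. Call $\mu$ *invariant* if $\phi_*\mu=\mu$.

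Fix a compactly supported continuous function $u\ge0$ such that the translates of $\{u>0\}$ cover $\partial^2G$. Put $\|\mu\|=\int u\,d\mu$. The currents of norm one form a compact set.

### Mass transport

A *marking* is a $G$-equivariant Borel assignment $z\mapsto D(z)\subset\mathcal D$, where $\mathcal D$ is a countable $G$-set with finite stabilizers. Its *mass* is
$$m_\mu(D)=\sum_{d\in G\backslash\mathcal D}\frac{\mu\{z:d\in D(z)\}}{|G_d|}.$$
By (H2), $m_\mu(\Gamma)$ is comparable to $\|\mu\|$. Mass has two further properties.

**(M1)** If there are equivariant Borel maps $D(z)\to D'(z)$ whose fibres all have at least $r$ elements, then $m(D)\ge r\,m(D')$. If all fibres have at most $r$ elements, then $m(D)\le r\,m(D')$. To see this, compute the mass of the graph of the map in $\mathcal D\times\mathcal D'$ by summing over each coordinate in turn.

**(M2)** The mass $m_{\phi_*\mu}(D)$ equals the $\mu$-mass of $z\mapsto D(\phi z)$, where $G$ now acts on $\mathcal D$ through $\phi$. Indeed, both equal
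$$\sum_{d\in\phi(G)\backslash\mathcal D}\frac{\mu\{z:d\in D(\phi z)\}}{|\phi(G)_d|}.$$

For a loxodromic $g$, and for distinct $p,q\in\Pi$, define
$$\eta_g=\sum_{h\in G/\langle g\rangle}\delta_{h(g^-,g^+)},\qquad \eta_{p,q}=\sum_{h\in G}\delta_{h(p,q)}.$$
The masses of $\Gamma$ for these measures are $|\Gamma(g^-,g^+)/\langle g\rangle|$ and $|\Gamma(p,q)|$. By (H2), they are therefore currents and, with uniform constants,
$$\|\eta_g\|\asymp\tau(g),\qquad \|\eta_{p,q}\|\asymp d_X(p,q),\qquad \tau(g)\ge r_0[E(g):\langle g\rangle]\quad(r_0>0).\tag{1}$$
The last inequality counts the edges of one $E(g)$-orbit modulo $\langle g\rangle$. Also $\phi_*\eta_g=\eta_{\phi g}$ and $\phi_*\eta_{p,q}=\eta_{\phi p,\phi q}$.

### Flaring

**Lemma 3.1.** *If there is no nonzero invariant current, there are $C\geq1$ and $0<\theta<1$ such that, for every current $\mu$ and $0\le i\le n$,*
$$\|\phi_*^i\mu\|\le C\max\{\theta^i\|\mu\|,\ \theta^{n-i}\|\phi_*^n\mu\|\}.\tag{2}$$

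*Proof.* Write $a_i=\|\phi_*^i\mu\|$ for $\mu\neq 0$. By compactness, the ratios $a_{i+1}/a_i$ are uniformly bounded above and away from zero. We claim that some $N$ satisfies $2a_N\le\max(a_0,a_{2N})$ for all $\mu$.

Otherwise, choose for each $N$ a current with $a_0,a_{2N}<2a_N$. If $a_i\le N^{-1/2}a_N$ for some $i\le N$, choose such an $i$, and otherwise take $i=0$. In either case,
$$a_i\le2N^{-1/2}(a_i+\dots+a_N).$$
Choose $j\in[N,2N]$ symmetrically, and put $\nu_N=\sum_{l=i}^j\phi_*^l\mu$. Then $\phi_*\nu_N-\nu_N=\phi_*^{j+1}\mu-\phi_*^i\mu$, and both terms on the right have norm $O(N^{-1/2})\|\nu_N\|$. A limit point of $\nu_N/\|\nu_N\|$ is a nonzero invariant current. This proves the claim.

By the claim, the sequence $(a_{lN})$ at least doubles in one direction from each interior term, and then keeps doubling in that direction. Together with the bound on consecutive ratios, this gives (2). ∎

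### Three properties of invariant currents

Let $\mu$ be invariant. Note that preimages of null sets under $\phi$ are null.

**Lemma 3.2.** *Let $D$ be a marking of finite mass, with $\phi$-equivariant Borel bijections $D(z)\to D(\phi z)$ for almost every $z$. Label the pairs $(z,d)$, $d\in D(z)$, by elements of a countable set, in a $G$-invariant Borel way. Suppose the bijections change labels by a fixed self-map $f$ of that set. Then almost every label is $f$-periodic.*

*Proof.* Give each label the mass of the submarking that carries it. By (M1) and (M2), this is a finite $f$-invariant measure on a countable set. By Poincaré recurrence its atoms are periodic. ∎

**Lemma 3.3.** *Suppose $\phi$ has no twins. For every marking $D$ and almost every $z$, the set $D(z)$ is empty or infinite.*

*Proof.* Mark each pair $z$ of parabolic points by the singleton $\{z\}$, and label it by its $G$-orbit. This marking has mass at most $m(\Gamma)$. A periodic label gives twins, so parabolic pairs form a null set by Lemma 3.2. Hence $\Gamma(z)$ is almost always infinite.

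Where $D(z)$ is finite and nonempty, regard it as a single element of the $G$-set of nonempty finite subsets of $\mathcal D$. By (M1), the resulting marking has mass at most $m(\Gamma)/r$ for every $r$. So it is almost always empty. ∎

**Lemma 3.4.** *Let $V$ be an invariant set of vertices of a $G$-tree. Suppose the groups $G_v$, $v\in V$, are relatively quasiconvex, the sets $\partial^2G_v$ are disjoint, and $\phi$ maps each of these groups into one of them. If $\mu\ne0$ is concentrated on $\bigcup_V\partial^2G_v$, then some return map sends some $G_v$ into itself and has a nonzero invariant current on $G_v$.*

*Proof.* Choose orbit representatives $v$, and let $\mu_v$ be the restriction of $\mu$ to $\partial^2G_v$. After conjugation, $\phi$ gives maps $\phi_v:G_v\to G_{f(v)}$. Invariance says that $\mu_w=\sum_{f(v)=w}(\phi_v)_*\mu_v$. There are finitely many representatives, so $\mu_w=0$ unless $w$ is $f$-periodic. Compose the maps around a cycle on which the currents are nonzero. ∎

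## 4. Train tracks

We adapt the Bestvina–Handel argument to endomorphisms and finite edge groups.

**Lemma 4.1.** *Suppose $T_0$ is nontrivial. There is a nontrivial tree $T$ relative to $\mathcal P$, with finite edge stabilizers, such that $\phi$ maps elliptic subgroups to elliptic subgroups and one of the following holds.*

1. *$\phi(G)$ is elliptic.*
2. *There are an invariant metric on $T$, a number $\lambda\ge1$, and a $\phi$-equivariant quasi-isometric embedding $f:T\to T$ taking vertices to vertices. Every $f^n$ is injective on each edge and stretches it by $\lambda^n$. If $\lambda=1$, then $f$ maps edges to edges.*

*Proof.* Let $k$ bound the orders of the edge stabilizers of $T_0$. Consider the nontrivial trees relative to $\mathcal P$ whose edge stabilizers have order at most $k$ and whose elliptic family is mapped into itself by $\phi$. These include $T_0$. By Lemma 2.1, one of them has a maximal elliptic family $\mathcal E$.

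Suppose $\phi(G)\notin\mathcal E$. Precomposing the action with $\phi$ gives another such tree. By maximality, $H\in\mathcal E$ if and only if $\phi(H)\in\mathcal E$. Equivariant maps between cocompact trees with the same elliptic subgroups are quasi-isometries. So the maps considered below are quasi-isometric embeddings.

Consider pairs $(T,f)$, where $T$ is such a tree with $\mathrm{ell}(T)=\mathcal E$, and $f$ is $\phi$-equivariant and sends vertices to vertices and edges to edge paths. The paths may be constant or unreduced. Let $A$ be the transition matrix, whose $(i,j)$ entry counts crossings of the $i$th edge orbit by the image of the $j$th. It is not nilpotent, so its spectral radius is at least one.

Each of the following moves lowers the number of edge orbits without increasing the spectral radius.

- Pass to the minimal subtree, composing $f$ with the projection onto it.
- If $T$ is minimal and $A$ is reducible, collapse a proper invariant set of edge orbits. By maximality, $\mathcal E$ is unchanged.
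- Suppose $A$ is irreducible and a valence-two vertex separates edges $e_1,e_2$ in different orbits. Take a positive vector $y$ with $Ay=\lambda y$, and say $y_2\le y_1$. Compose $f$ with the map collapsing $e_1$ and stretching $e_2$ over $e_1\cup e_2$, then erase the vertex. The matrix $B$ of that map satisfies $By\le y$. The new transition matrix has the nonzero eigenvalues of $AB$, and $ABy\le\lambda y$.

By Lemma 2.1, these moves end with an irreducible matrix of bounded size. Only finitely many such integer matrices have spectral radius below a given bound. So the least spectral radius $\lambda$ is attained by a pair with irreducible matrix. Call every such pair *optimal*, and give it the Perron–Frobenius metric, so that $f$ traverses edge images at speed $\lambda$.

If $\lambda=1$, then $A$ is a permutation matrix and we are done. Suppose $\lambda>1$. Subdividing at $f^{-m}(V(T))$ preserves optimality and makes edges arbitrarily short. We show by induction on $n$ that, for every optimal pair, $f^n$ is locally injective at every point $x$ with exactly two directions.

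Suppose this fails for $n=1$. Subdivide so that $x$ is a vertex and no edge has both ends in $Gx$. The two image paths at $x$ share their first edge. Move $f(x)$ equivariantly across that edge. This lowers an entry of an irreducible matrix and raises none, contradicting the minimality of $\lambda$.

Suppose it first fails for $n>1$. The directions at $x$ map under $f^{n-1}$ to distinct directions at a vertex $v$, and $f$ identifies these. By the case $n=1$, the vertex $v$ is a branch vertex, so $x\notin Gv$. Subdivide until the corresponding edges $e_1,e_2$ have the same image edge and their closed translates avoid $x$.

Fold $e_1$ and $e_2$ equivariantly by a map $q:T\to T'$, and write $f=hq$. The $\phi$-equivariant map $h$ shows that $T'$ has no inversions, has edge stabilizers of order at most $k$, and has elliptic family $\mathcal E$. Put $f'=qh$. The transition matrices of $f$ and $f'$ factor as $HQ$ and $QH$. They have the same spectral radius. The second is irreducible because $q$ is onto and $h$ collapses no edge. So $(T',f')$ is optimal.

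But $q$ is a local homeomorphism at $x$, and $(f')^{n-1}q=qf^{n-1}$ is not locally injective there. This contradicts the inductive hypothesis. ∎

## 5. There are no invariant currents

**Proposition 5.1.** *An admissible map with no twins and no periodic axis has no nonzero invariant current.*

*Proof.* Suppose $\mu$ is such a current.

**Step 1: if $T_0$ is nontrivial, then $\mu$ is concentrated on the vertex groups of the tree $T$ of Lemma 4.1.**

This is clear if $\phi(G)$ is elliptic, so let $f$ be the train track map. For $z=(\xi,\eta)$, let $\ell(z)$ be the oriented geodesic from $\pi\xi$ to $\pi\eta$ in $T$. By (H5), its edges form a marking of finite mass. Apply Lemma 3.3 to its first and last edges, where these exist. It follows that $\ell(z)$ is almost always a point or a bi-infinite line.

Let $Z$ be the set where $\ell(z)$ is a line. By (H5), $\phi^{-1}Z=Z$, and for $z\in Z$ the line $\ell(\phi z)$ is obtained by tightening $f(\ell(z))$. We must show that $Z$ is null. All markings in the rest of this step are empty off $Z$.

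A turn is *illegal* if some iterate of $f$ identifies its two directions. A path without illegal turns is *legal*. The map $f$ sends legal paths injectively to legal paths. Let $I(z)$ be the set of illegal turns of $\ell(z)$. It has finite mass. By Lemma 3.3, it almost never has a first or last element.

*No illegal turn disappears.* Put $\ell=\ell(z)$ and $\ell'=\ell(\phi z)$. Given an illegal turn $y$ of $\ell'$, consider the first time that $f|_\ell$ reaches $y$. Let $J$ be the maximal legal segment of $\ell$ traversed just before that time. Then $f(J)\cap\ell'$ is a nondegenerate, positively oriented legal segment, so it ends at $y$. The segment $J$ has a terminal turn, since otherwise $f(J)$ would follow $\ell'$ past $y$.

Sending $y$ to that terminal turn defines an order-preserving equivariant injection $I(\phi z)\to I(z)$. By (M2), its source and target have the same finite mass. So it is almost always a bijection.

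Therefore, when $\ell$ has illegal turns, the maximal legal segments of $\ell$ and $\ell'$ are almost always matched sequences $(J_i)_{i\in\mathbb Z}$ and $(J_i')_{i\in\mathbb Z}$, with $f(J_i)\cap\ell'\subset J_i'$. Since $f(\ell)$ covers $\ell'$, we have
$$f(J_i)\supset J_i',\quad\text{with matching orientations.}\tag{3}$$

If $\lambda>1$, legal lines form a null set. Indeed, a power of $f$ maps every edge over at least two edges, so (M1) and (M2) show that the finite mass of edges on legal lines is at least twice itself. If $\lambda=1$ and $\ell$ is legal, let the $J_i$ be its edges. Then (3) again holds. In all cases, call the $J_i$ *pieces*.

*Marked points.* Let $J_i^{(n)}$ be the piece of $\ell(\phi^nz)$ corresponding to $J_i$. By (3), the intervals $(f^n|_{J_i})^{-1}(J_i^{(n)})$ are nested. Let $x_i\in J_i$ be the limit of their initial points. Then $f$ carries the marked points of $z$ to those of $\phi z$.

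The initial point of $J_i^{(n)}$ is the point where $f^n(J_{i-1})$ and $f^n(J_i)$ separate. So $x_i$ depends only on the finite edge paths $J_{i-1}$ and $J_i$. In particular, all marked points belong to one countable set.

For each $r$, label the piece $J_i$ by the $G$-orbit of $(x_i,\dots,x_{i+r})$. By Lemma 3.2, for almost every $z\in Z$, each finite set of its marked points is fixed pointwise by some map $gf^n$ with $n\ge1$.

*A periodic element.* Suppose $\mu(Z)>0$ and take a generic $z\in Z$. We have $x_i\ne x_{i+2}$. By Lemma 3.3, each $G$-orbit occurring among the pairs $(x_i,x_{i+2})$ occurs infinitely often. So there are $j\ge i+3$ and $h\in G$ with $h(x_i,x_{i+2})=(x_j,x_{j+2})$. The element $h$ moves an oriented segment coherently along a line. It is therefore hyperbolic on $T$, and so loxodromic in $G$.

Choose $gf^n$ fixing these four points, and put $\psi=\mathrm{ad}_g\phi^n$. Every $\psi^r(h)$ sends $(x_i,x_{i+2})$ to $(x_j,x_{j+2})$. Only finitely many elements do so, because arc stabilizers are finite. Since $\psi$ is injective, $\psi^r(h)=h$ for some $r\ge1$. This gives a periodic axis, a contradiction. So $\mu(Z)=0$.

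**Step 2: reduction to a factor.**

By Step 1 and Lemma 3.4, a return map has a nonzero invariant current on a proper vertex group. The factors of that group are the factors of $G$ contained in it. So the restricted map is admissible, and it has no twins or periodic axis.

By Lemma 2.1(ii), repeating this ends at a factor. The factor is not parabolic, since it carries a nonzero current. By admissibility, we may now assume that $G$ is non-elementary and one-ended relative to $\mathcal P$, and that $\phi$ is an automorphism.

**Step 3: reduction to a surface.**

Every vertex of the tree in (J2) is parabolic or QH. Take a coned-off Cayley graph for each QH vertex group, and identify cone vertices as this tree prescribes. The result is a model for $G$, made of blocks meeting at parabolic cut vertices. The automorphism $\phi$ induces a quasi-isometry preserving this structure.

For $z\in\partial^2G$, consider the cut vertices at which its geodesics pass from one block to another. The consecutive pairs of these form a marking of mass at most $m(\Gamma)$. Label each pair by its orbit. A periodic label gives twins, so by Lemma 3.2 there is almost always at most one such vertex.

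If there is exactly one, the edges of $\Gamma(z)$ incident to it form a finite nonempty set. By Lemma 3.3 this almost never happens. So $\mu$ is concentrated on the QH groups. By Lemma 3.4, a return automorphism $\psi$ of a QH group fixes a nonzero current $\nu$.

**Step 4: surfaces.**

Pass to a characteristic finite-index orientable surface subgroup, and give the surface a finite-area hyperbolic metric. Then $\nu$ is a Radon measure on geodesics of $\mathbb H^2$. The map $\psi$ preserves the cusps and has no periodic non-peripheral conjugacy class. By the Nielsen–Thurston classification, a power of it is pseudo-Anosov.

Its stable and unstable measured laminations $\Lambda^\pm$ are compactly supported, so the intersection numbers $i(\nu,\Lambda^\pm)$ are finite. This power fixes $\nu$ and rescales both laminations nontrivially, so both numbers vanish. But every complete geodesic crosses $\Lambda^+$ or $\Lambda^-$ transversely. Hence $\nu=0$, a contradiction. ∎

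## 6. Intersections of iterated images

This section is needed only when $\phi$ is not onto. For $g\notin\phi(G)$, put
$$L_{n,g}=\phi^n(G)\cap g\phi^n(G)g^{-1}.$$

**Lemma 6.1.** *There is $n_0\geq1$ such that every $L_{n_0,g}$ is elementary.*

*Proof.* Precompose the action on $T_0$ with powers of $\phi$. The elliptic families increase, so they stabilize by Lemma 2.1. We obtain a minimal tree $T$, possibly a point, and an integer $n_*$ such that
$$H\in\mathrm{ell}(T)\iff\phi(H)\in\mathrm{ell}(T)\iff\phi^{n_*}(H)\in\mathrm{ell}(T_0).$$
Let $k$ bound the orders of edge stabilizers, and let $b$ be the bound of Lemma 2.1(i).

*Non-elliptic intersections.* Fix $N$, and let $S$ be the minimal subtree of $H=\phi^N(G)$. There are at most $b$ orbits under $H$ of oriented edges starting at branch vertices of $S$. So at most $kb^2$ double cosets $Hg'H$ have the property that $S\cap g'S$ contains a tripod.

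Suppose $n\le N$ and $L_{n,g}$ is non-elementary and non-elliptic. Put $g'=\phi^{N-n}(g)$. Then $H\cap g'Hg'^{-1}=\phi^{N-n}(L_{n,g})$ is non-elliptic and not virtually cyclic. Since edge stabilizers have bounded order, its minimal subtree contains a tripod. This subtree lies in $S\cap g'S$.

Different values of $n$ give different double cosets, because $g'\in\phi^{N-n}(G)\setminus\phi^{N-n+1}(G)$. As $N$ is arbitrary, this case occurs for at most $kb^2$ values of $n$.

*Elliptic intersections.* Suppose $L_{n,g}=\phi^n(A)=g\phi^n(A')g^{-1}$ is non-elementary and elliptic. Let $r$ be the number of conjugacy classes of factors, and suppose $n>n_*+r$. Then $\phi^{n-1}(A)$ and $\phi^{n-1}(A')$ lie in non-parabolic factors $B$ and $B'$ whose conjugacy classes are periodic.

By admissibility, $\phi$ maps each such factor onto a factor and permutes their conjugacy classes. The factors $\phi(B)$ and $g\phi(B')g^{-1}$ have infinite intersection, so they are equal. Hence $B'=hBh^{-1}$ for some $h$, and $g\phi(h)$ normalizes $\phi(B)$. It follows that $g\in\phi(G)$, a contradiction. ∎

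**Lemma 6.2.** *Suppose $\phi$ has no periodic axis. There is $\varepsilon>0$ such that $\tau(u)\ge\varepsilon\tau(\phi^au)$ whenever $a\geq0$ and $\phi^a(u)$ lies in some $L_{n_0,g}$.*

*Proof.* We may assume that $u$ is loxodromic. By (H3) and cocompactness of $\phi^{n_0}(G)$ on its space of boundary pairs, only finitely many double cosets give a group $L_{n_0,g}$ containing a loxodromic. Each such group is two-ended. So the axes of all their loxodromic elements lie in a finite set $\mathcal C$ of $G$-orbits.

Put $u_i=\phi^i(u)$ and $D_i=[E(u_i):\phi E(u_{i-1})]$. We have $\phi E(u_{i-1})=E(u_i)\cap\phi(G)$. So $D_i$ is at most the number of cosets $h\phi(G)$ for which $h\phi(\partial^2G)$ contains $(u_i^-,u_i^+)$. By (H3) and cocompactness, this is at most a constant $D$.

Suppose $i\ge n_0$ and $D_i>1$. Choose $g\in E(u_i)\setminus\phi(G)$. A power of $u_i$ lies in $L_{n_0,g}$, so the orbit of its axis belongs to $\mathcal C$. The axes of the $u_i$ lie in distinct orbits, so this happens at most $|\mathcal C|$ times. Therefore
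$$[E(u_a):\langle u_a\rangle]\le D^{n_0+|\mathcal C|}[E(u):\langle u\rangle].$$
The ratio $\tau(w)/[E(w):\langle w\rangle]$ depends only on the orbit of the axis of $w$, so it is bounded on $\mathcal C$. Apply this to $w=u_a$, and use the last inequality of (1) for $u$. ∎

## 7. Proofs of Theorem A and Corollary B

### The tree of spaces

Let $F:G\sqcup\Pi\to G\sqcup\Pi$ be the map induced by $\phi$. Form the graph $Y$ from $M\times_GX$ by joining each vertex $[m,x]$ to $[mt^{-1},F(x)]$. We call this the *upward* direction.

The graph $Y$ projects to the Bass–Serre tree of $M$, with copies of $X$ as fibres. Every vertex of the Bass–Serre tree has exactly one upward neighbour. So each geodesic in that tree ascends and then descends.

Call the components of the subgraph spanned by cone vertices *cusp trees*. Since $F$ is injective on $\Pi$, each cusp tree projects injectively to the Bass–Serre tree. It is therefore isometrically embedded in $Y$.

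The quotient of a cusp tree by its stabilizer is a component of the finite directed graph of the map $G\backslash\Pi\to G\backslash\Pi$. Each edge group equals the group at its lower end. So the stabilizers of cusp trees are exactly the conjugates of the suspensions.

### Necessity

Suppose $M$ is hyperbolic relative to the suspensions. Twins $P\ne P'$ give an element of infinite order stabilizing two cusp trees. Their stabilizers are distinct, since they meet $G$ in $P$ and $P'$. This contradicts almost malnormality of the peripheral structure.

Suppose $sh^is^{-1}=h^j$, with $h$ loxodromic in $G$ and $s$ of positive height. If $h$ stabilized a cusp tree, it would fix that tree's vertex over $t^{-n}G$ for large $n$. Then $\phi^n(h)$ would be parabolic in $G$, which is false. So $h$ is loxodromic in $M$, and $\langle h,s\rangle$ is virtually cyclic. This is impossible, since the height homomorphism has infinite image and infinite kernel on this subgroup.

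### Sufficiency for admissible maps

Assume $\phi$ is admissible and has no twins or periodic axis. The elementary cases are immediate, so let $G$ be non-elementary. By Proposition 5.1, inequality (2) holds. By (H3), $F$ is a quasi-isometric embedding. Pushing paths upward then shows that fibres are uniformly properly embedded in $Y$.

**Step 1: $Y$ is hyperbolic.**

A *$\rho$-ladder* consists of points $x_i,y_i$ in the fibres over a Bass–Serre geodesic, with $d_Y(x_i,x_{i+1})\le\rho$ and $d_Y(y_i,y_{i+1})\le\rho$. Let $d_i$ be the distance from $x_i$ to $y_i$ in their fibre.

We use the Bestvina–Feighn combination theorem [BF], in its form for possibly non-proper spaces [KS]. It says that a tree of uniformly hyperbolic spaces, with uniformly quasi-isometrically embedded edge spaces, is hyperbolic if the following condition holds:

> There is $m$ such that, for every $\rho$, every $\rho$-ladder indexed by $[-m,m]$ with $d_0$ sufficiently large in terms of $\rho$ satisfies $2d_0\le\max(d_{-m},d_m)$.

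Below, $K$ denotes additive constants that may depend on $\rho$ and on the length of the ladder. Multiplicative constants depend on neither.

*Ascending ladders.* For an ascending ladder indexed by $[0,n]$, there is $g\in G$ such that every $d_i$ is within $K$ of $|\phi^ig|$. Fix $i$. The closing lemma for the action through $\phi^i$ gives $s$ in a finite set with $\tau(\phi^i(gs))\ge|\phi^ig|-K$. If $gs$ is not loxodromic, then $d_i\le K$. Otherwise apply (1) and (2) to $\eta_{gs}$. After enlarging $C$, we get in both cases
$$d_i\le C\max\{\theta^id_0,\ \theta^{n-i}d_n\}+K.\tag{4}$$

*Ladders with a peak.* Suppose a ladder ascends for $a\ge n_0$ steps to the index $j$, and then descends for at least $n_0$ steps. We claim that
$$d_{j-a}\ge\varepsilon d_j-K.\tag{5}$$

Translate the ladder so that the top fibre is $X$ and the upward maps along the two branches are $F^a$ and $gF^{n_0}$, with $g\notin\phi(G)$. Put $H=\phi^a(G)$, $H'=\phi^{n_0}(G)$ and $L=H\cap gH'g^{-1}$. The points $x_j,y_j$ are within $K$ of both $H$ and $gH'$. By (H4), the group vertices of $[x_j,y_j]$ far from its ends lie in the set $W$ of elements within word distance $\sigma$ of both $H$ and $gH'$.

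For $v\in W$, choose words $c,c'$ of length at most $\sigma$ with $vc\in H$ and $vc'\in gH'$. Elements with the same pair $(c,c')$ lie in the same $L$-orbit. Thus $W$ consists of finitely many $L$-orbits, and it is nonempty for only finitely many double cosets $HgH'$. The constants that follow are therefore uniform in $g$.

By Lemma 6.1, $L$ is elementary. If it is finite or parabolic, then $d_j\le K$. Otherwise it is virtually generated by a loxodromic, and there is $w\in L$ with $d_X(wx_j,y_j)\le K$ and $d_j\le\tau(w)+K$. Write $w=\phi^a(u)$. Since $F^a$ is a quasi-isometric embedding, $d_{j-a}\ge\tau(u)-K$. Lemma 6.2 now gives (5).

*General ladders.* Take $m\ge2n_0$ even, with $C\theta^{m/2}\le\varepsilon/2$. Consider a ladder on $[-m,m]$. By symmetry, assume that its highest index is $j\ge0$. By (4),
$$d_0\le C\max\{\theta^md_{-m},\ \theta^jd_j\}+K.\tag{6}$$

If $m-j<n_0$, then $j\geq m/2$, and $d_j\le C_1d_m+K$ because $F$ is Lipschitz.

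If $m-j\ge n_0$, then (5) and (4) give
$$\varepsilon d_j-K\le d_{-m/2}\le C\theta^{m/2}(d_{-m}+d_j)+K.$$
Hence $d_j\le(2C/\varepsilon)\theta^{m/2}d_{-m}+K$.

In both cases, (6) yields $d_0\le C_2\theta^{m/2}\max(d_{-m},d_m)+K$. Choosing $m$ with $C_2\theta^{m/2}\le1/4$ proves the flaring condition.

**Step 2: distinct cusp trees have uniformly bounded projections to each other.**

Otherwise, arbitrarily long geodesics in cusp trees stay uniformly close to other cusp trees. After trimming its ends, such a geodesic lies over the projections of both trees, and the corresponding cone vertices are at bounded distance in each fibre. At least half of the geodesic is monotone.

So there is $K_0$ such that, for arbitrarily large $n$, some distinct $p,q\in\Pi$ satisfy $d_X(p,q)\le K_0$ and $d_X(F^{2n}p,F^{2n}q)\le K_0$. Applying (1) and (2) to $\eta_{p,q}$ gives
$$1\le d_X(F^np,F^nq)\le C_3\theta^nK_0,$$
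a contradiction.

**Step 3: a model for $M$.**

Collapse each cusp tree to a vertex, obtaining a graph $\widehat Y$. It is quasi-isometric to the cone-off of $Y$ over uniformly quasiconvex subsets, so it is hyperbolic [Bo, §7]. The action of $M$ has finite quotient and finite edge stabilizers. Its infinite vertex stabilizers are the conjugates of the suspensions. It remains to prove that $\widehat Y$ is fine.

Take a circuit of length at most $n$. Lift it to a closed path in $Y$ by inserting a geodesic in each cusp tree that it visits. These cusp trees are distinct. Projecting the rest of the path to one of them and using Step 2 bounds the length of the inserted geodesic in terms of $n$. So the lifted path has bounded length.

Push this path up to its highest fibre. Adjacent group vertices map to elements at bounded word distance, which we join by short Cayley paths. Now consider a passage from a group vertex $m$ through a cusp tree to a group vertex $m'$. The images $mt^{-a}$ and $m't^{-a'}$, with $a,a'$ bounded, lie at bounded word distance from the peripheral coset belonging to that cusp tree. Join them through its cone vertex. Distinct cusp trees give distinct cone vertices.

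We obtain a closed path of bounded length in $X$ that visits each of these cone vertices exactly once. The two edges at such a vertex either coincide or lie on a circuit of bounded length. Since $X$ is fine and has finite quotient, their other endpoints are at bounded word distance.

It follows that $m^{-1}m'$ lies in a finite set depending only on $n$. Thus successive group vertices of the original circuit differ by elements of a finite set. Only finitely many circuits of length at most $n$ contain a given edge, so $\widehat Y$ is fine.

This proves the criterion for every admissible $\phi$.

### Admissibility in the three cases

In case (a), $\phi(G)=G$ and $\phi$ permutes the factors.

In case (c), all factors are parabolic. Every finitely generated subgroup acts cocompactly on a subtree of the Bass–Serre tree, which is a model, and so is relatively quasiconvex (see [BW]).

In case (b), we may assume that there is no periodic axis. Suppose a return map $\psi$ sends a factor $B$ into itself. Delzant [De] proved that a hyperbolic group has only finitely many conjugacy classes of subgroups isomorphic to a given finitely presented one-ended group. So $\psi^j(B)=g\psi^i(B)g^{-1}$ for some $i<j$ and $g\in B$.

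The map $\mathrm{ad}_{g^{-1}}\psi^{j-i}$ is then an automorphism of $\psi^i(B)\cong B$ with no periodic axis. There are no parabolic vertices, so the tree in (J2) is a single QH vertex. Thus $B$ is virtually a closed surface group. One-ended subgroups of $B$ have finite index, so Euler characteristic forces $\psi(B)=B$.

Every factor embeds in a periodic factor, so all factors are virtually surface groups. A finite graph of locally quasiconvex hyperbolic groups with finite edge groups is locally quasiconvex [BW]. Hence $\phi(G)$ is quasiconvex. This completes the proof of Theorem A. ∎

*Proof of Corollary B.* Hyperbolic groups contain no Baumslag–Solitar groups. Conversely, if $M$ is not hyperbolic, Theorem A gives a return map $\psi=\mathrm{ad}_s$ sending some $E(h)$ into itself. Let $N$ be the index of a normal infinite cyclic subgroup of $E(h)$. The $N$th powers in $E(h)$ generate an infinite cyclic group $\langle c\rangle$, which $\psi$ maps into itself. So $\psi^2(c)=c^d$ with $d\ge1$, and $\langle c,s^2\rangle\cong BS(1,d)$. ∎

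## 8. Proof of Theorem C

Now $\phi$ is an automorphism. Let $\mathcal H$ be the family of finitely generated polynomial subgroups. It is countable, contains $\mathcal P$, and is invariant under conjugation by $M$.

For $s\in M$ of positive height, let $\mathrm{Pol}(s)$ be the subgroup of those $g\in G$ for which $|s^ngs^{-n}|$ is polynomially bounded in $n\geq0$. Since $\phi$ is coarsely Lipschitz on $X$, this subgroup is polynomial.

**Lemma 8.1.** *If $s$ has positive height and normalizes an infinite $H\in\mathcal H$, then $H\le\mathrm{Pol}(s)$. The same holds for any two-ended subgroup of $G$ normalized by $s$.*

*Proof.* Parabolic subgroups have bounded orbits, and automorphisms of two-ended groups grow at most linearly. So assume that $H$ is non-elementary, and put $\psi=\mathrm{ad}_s$.

We use Paulin's commutator estimate. If two isometries of a $\delta$-hyperbolic space move $x$ and $y$ by at most $D$, then their commutator moves by $O(\delta)$ all points of $[x,y]$ outside an $O(D+\delta)$-neighbourhood of the ends.

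Choose a finite generating set $S$ of $H$ with more distinct commutators than acylindricity allows to move a long segment by $O(\delta)$. Then any two points moved at most $D$ by $\psi^n(S)$ are at distance $O(D+1)$, uniformly in $n$.

Choose points $x_n$ with polynomially bounded displacement under $\psi^n(S\cup\psi S)$. Both $x_n$ and $x_{n+1}$ have polynomially bounded displacement under $\psi^{n+1}(S)$. So $d(x_n,x_{n+1})$ is polynomially bounded, and hence so is $d(1,x_n)$. Thus $S\subset\mathrm{Pol}(s)$. ∎

**Lemma 8.2.** *A finitely generated, non-elementary, non-polynomial subgroup $R$ splits over a virtually cyclic group relative to all members of $\mathcal H$ contained in it.*

*Proof.* Pass to a subsequence along which the displacement $\ell_n$ of the $\phi^n$-image of a generating set dominates every polynomial. Rescale $X$ by $1/\ell_n$ and take the Bestvina–Paulin limit. This gives a nontrivial minimal action of $R$ on an $\mathbb R$-tree. Elements of polynomial subgroups have translation length zero, so each member of $\mathcal H$ in $R$ fixes a point.

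The maps $\phi^n$ are injective and the action on $X$ is acylindrical. So the stability lemma [GH, Lemma 4.7] applies to $R$. Stabilizers of tripods and of unstable arcs have uniformly bounded order. Arc stabilizers, and subgroups preserving a line and its ends, are finite-by-abelian and hence elementary.

A parabolic arc stabilizer is finite. Indeed, for any finite subset $A$ of it, $\phi^n(A)$ fixes a cone vertex $p_n$ and moves by $o(\ell_n)$ some point at distance at least a constant times $\ell_n$ from $p_n$. It therefore moves a long segment starting at $p_n$ by $O(\delta)$, and acylindricity bounds $|A|$. So all arc stabilizers are virtually cyclic.

These properties verify the hypotheses of Guirardel's relative Rips theorem [Gu, Theorem 5.1]: the ascending chain condition holds, and unstable arcs have finite stabilizers. For every finite subfamily of our elliptic subgroups, that theorem gives two alternatives. Either $R$ splits relative to the subfamily over the stabilizer of an unstable arc or a tripod, or the tree is a graph of actions with simplicial, surface and axial pieces.

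Suppose the first alternative holds for every finite subfamily. Take an increasing exhaustion by finite subfamilies, and maximal relative splittings over finite groups of the given bounded order. Their elliptic families increase, so they stabilize by Lemma 2.1(i). This gives a nontrivial splitting relative to the whole family.

Otherwise we have a graph of actions. An axial piece would have an elementary stabilizer acting on a line with dense orbits. Such a group is not virtually cyclic, and it is not parabolic because parabolic elements are elliptic. So there are no axial pieces. An edge of a simplicial piece, or an essential simple closed geodesic in the orbifold of a surface piece, now gives a splitting over a virtually cyclic group in which all point stabilizers are elliptic. ∎

### Construction of $\mathcal Q$

Split $G$ repeatedly over finite groups relative to $\mathcal H$. By Lemma 2.1(ii) and König's lemma, this process ends. The resulting infinite vertex groups are the maximal infinite subgroups that are elliptic in all such splittings. So $M$ permutes them by conjugation.

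Fix one of them, $B$, and let $N$ be its normalizer in $M$. Then $N$ contains elements of positive height. If $B$ is elementary, it is polynomial, and we put $\mathcal Q_B=\{B\}$.

Otherwise, let $J$ be the tree from (J1) for $B$, over virtually cyclic groups and relative to the members of $\mathcal H$ in $B$. By invariance, the action extends to $N$. The edge groups of $J$ in $B$ are two-ended, and the vertex groups are finitely generated. Since $B\backslash J$ is finite, each of these groups is normalized by an element of positive height.

By Lemma 8.1, edge groups and elementary vertex groups are polynomial. Non-elementary rigid vertex groups are polynomial too. Otherwise Lemma 8.2 would give a relative refinement of $J$ in which such a group is not elliptic.

Define a forest as follows. It has one node for each rigid vertex of $J$, carrying that vertex group. It has one node for each boundary subgroup of each QH vertex, carrying that boundary subgroup. Each edge of $J$ joins the nodes at its two ends whose groups contain its stabilizer.

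The boundary subgroups of a QH group are its maximal two-ended subgroups containing an infinite member of $\mathcal H$. So $N$ acts on the forest. The quotient by $B$ is finite, and all node groups are polynomial, using Lemma 8.1 for the boundary subgroups.

Regard each rigid group as hyperbolic relative to itself, and each QH group as hyperbolic relative to its boundary subgroups. Bigdely and Wise [BW, Theorem 1.4] show that a finite graph of relatively hyperbolic groups with parabolic edge groups is hyperbolic relative to the stabilizers of the components of this forest. Let $\mathcal Q_B$ be representatives of those stabilizers. They are infinite and finitely generated. Every infinite member of $\mathcal H$ in $B$ lies in a node group, and so in a conjugate of a member of $\mathcal Q_B$.

*Each $Q\in\mathcal Q_B$ is polynomial.* Let $U$ be its component. Choose $s\in N$ of positive height that fixes a node of $U$ and acts trivially on the finite graph $Q\backslash U$. Every edge of $U$ is then fixed by an element of the coset $Qs$.

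On this coset, write $s_1\sim s_2$ if $|s_2^ns_1^{-n}|$ is polynomially bounded. This is an equivalence relation. If $s_1$ and $s_2$ fix the same node, then $s_2=qs_1$ with $q$ in the node group, and
$$s_2^ns_1^{-n}=\prod_{i=0}^{n-1}s_1^iqs_1^{-i}.$$
By Lemma 8.1, $s_1\sim s_2$. Since $U$ is connected, all elements of $Qs$ that fix a node are equivalent. In particular $s\sim qsq^{-1}$ for every $q\in Q$, which says that $Q\le\mathrm{Pol}(s)$.

Let $\mathcal Q$ be the union of the $\mathcal Q_B$ over conjugacy representatives $B$. The group $G$ is hyperbolic relative to these groups $B$, and hence relative to $\mathcal Q$ by [O1, Theorem 2.40].

### Conclusion

Every infinite member of $\mathcal H$ is conjugate into a member of $\mathcal Q$. An arbitrary infinite polynomial subgroup therefore contains no $\mathcal Q$-loxodromic element, and so is $\mathcal Q$-parabolic by (H1). This proves assertion 1. It also shows that the conjugates of members of $\mathcal Q$ are exactly the maximal infinite polynomial subgroups, so $\phi$ permutes them.

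Suppose two of them were twins for $\mathrm{ad}_s$. By maximality $s$ normalizes both, and by Lemma 8.1 both lie in the polynomial subgroup $\mathrm{Pol}(s)$. This contradicts maximality. A periodic axis relative to $\mathcal Q$ would likewise give a polynomial two-ended subgroup that is not $\mathcal Q$-parabolic. So Theorem A(a) applies to $(G,\mathcal Q)$ and proves assertion 2.

Finally, let $g$ be $\mathcal Q$-loxodromic, and let $a_n$ be the translation length of $\phi^n(g)$ in a model for $(G,\mathcal Q)$. By (1) and (2) for this pair,
$$r_0\le a_i\le C\max\{\theta^ia_0,\ \theta^{n-i}a_n\}\qquad(0\le i\le n).$$
Fix $i$ with $C\theta^ia_0<r_0$. Then $a_n\ge (r_0/C)\theta^{i-n}$ for all $n\geq i$. The graph $X$ maps equivariantly and coarsely Lipschitz to this model, so assertion 3 follows. ∎
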